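\documentclass{amsart}
\usepackage{amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\sph{\mathbb{S}}
\newcommand\ep{\varepsilon}
\newcommand\WF{\operatorname{WF}}
\newcommand\supp{\operatorname{supp}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\spec{\operatorname{spec}}
\newcommand\dist{\operatorname{dist}}
\newcommand\cR{\mathcal{R}}
\newcommand\cU{\mathcal{U}}
\newcommand\cN{\mathcal{N}}
\newcommand\cL{\mathcal{L}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cK{\mathcal{K}}
\newcommand\cH{\mathcal{H}}
\newcommand\cP{\mathcal{P}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{Def*}{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

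\begin{document}

\title[Analytic singularities in many-body scattering]
{Propagation of analytic singularities in many-body scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the analytic singularities of the scattering matrices of a many-body
Hamiltonian $H=\Delta+\sum_aV_a$. The interactions may have Coulomb or other
$\Delta$-compact local singularities, they may decay like any negative power of
the distance, and the subsystems may have arbitrary bound states. If the $V_a$
are analytic near infinity, as they are for atoms and molecules, we prove that
the analytic wave front relation of the S-matrix between two stable channels, in
particular of the free-to-free S-matrix, is contained in the relation defined by
classical trajectories broken at the collision planes. If the $V_a$ are only
symbols near infinity, the same argument gives the $C^\infty$ statement, which
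Vasy proved for potentials that are smooth everywhere.
\end{abstract}

\maketitle

\section{Introduction}

This paper locates the analytic singularities of many-body S-matrices.
Vasy \cite{V2} showed that the $C^\infty$ wave front relation of the free-to-free
S-matrix lies in the broken geodesic flow on the sphere at time $\pi$. He assumed
that the potentials are smooth and polyhomogeneous of order $-1$, and that no
subsystem has a bound state; the three-body case is in \cite{V1}. In \cite{V3} he
admitted bound states. That paper covers the channels lying in the discrete
spectrum of their cluster Hamiltonians, and further channels if the potentials
are Schwartz, and it points out that smooth symbols of any negative order could
be used. We prove the corresponding theorem for the \emph{analytic} wave front
set, and in both categories we allow singular potentials. The result therefore
applies to the Coulomb Hamiltonian itself.

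In relativistic S-matrix theory the analytic statement is taken as a postulate,
under the names of macrocausality and microanalyticity \cite{IS,KS}. It says that
a transition amplitude decays exponentially as the experiment is dilated, unless
a classical multiple collision can produce the transition. For Schr\"odinger
operators, the analyticity theorems known to us concern processes that start from
two clusters; see Balslev \cite{Ba} and Bommier \cite{Bo2}, and
\cite{Is,Sk,Bo1} for smoothness. Multiple collisions of the incoming particles do
not occur there.

We now fix the setting. Let $X=\R^n$ and let $\{X_a\}$ be a finite family of
subspaces, closed under intersection, which contains $X_0=X$ and $X_1=\{0\}$.
Write $X^a=X_a^\perp$ and $x=x_a+x^a$, and let $b\le a$ mean $X^b\subset X^a$.
With $\Delta\ge0$, $V_0=0$ and $V_a$ real, put
\[
H=\Delta+\sum_aV_a(x^a),\qquad H^a=\Delta_{X^a}+\sum_{b\le a}V_b,\qquad
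I_a=\sum_{b\not\le a}V_b .
\]
We use two hypotheses, in which $R,\rho,\mu>0$. Without loss, $\rho<1$ and
$1/\rho$ is not an integer.
\begin{itemize}
\item[(S)] $V_a(\Delta+1)^{-1}$ is compact on $L^2(X^a)$, and for $|x^a|>R$ the
function $V_a$ is smooth, with $\partial^\gamma V_a=O(|x^a|^{-\rho-|\gamma|})$
for all $\gamma$.
\item[(A)] In addition, $V_a$ has a holomorphic extension, of size
$O(|z|^{-\rho})$, to $\Gamma_\mu=\{z:\ |\re z|>R,\ |\im z|<\mu|\re z|\}$.
\end{itemize}
Coulomb and Yukawa potentials in $\R^3$ satisfy (A), and so does every compactly
supported $\Delta$-compact potential. Let
\[
\Lambda_a=\bigcup_{b<a}\spec_{pp}(H^b),\qquad
\Lambda'_a=\bigcup_{b\le a}\spec_{pp}(H^b),\qquad\Lambda=\Lambda'_1 ,
\]
so that $\Lambda$ consists of the thresholds and eigenvalues of $H$. Let
$Y_a=X\setminus\bigcup_{b\not\le a}X_b$ and $X'_a=X_a\cap Y_a$, and let $\sph'_a$
be the set of unit vectors in $X'_a$. Each $x$ lies in exactly one $X'_a$; we
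denote its index by $a(x)$. Then $x\in Y_a$ if and only if $a(x)\le a$.

A channel $\alpha$ consists of an index $a\ne1$ and a normalized eigenfunction
$\psi_\alpha$ of $H^a$, with eigenvalue $E_\alpha$. We call it \emph{discrete} if
$E_\alpha$ is in the discrete spectrum of $H^a$; the free channel $a=0$ is
discrete. We call it \emph{stable} if it is discrete, or if
$E_\alpha\notin\Lambda_a$ and the $V_b$ with $b\not\le a$ decay rapidly at
infinity (exponentially, when (A) is assumed). The wave operators
$W^\pm_\alpha:L^2(X_a)\to L^2(X)$, taken in the momentum representation and
modified if the forces have long range, are recalled in
Section~\ref{sec:wave}. For a second channel $\beta$, with index $b$, the
operator $S_{\beta\alpha}=(W_\beta^+)^*W_\alpha^-$ conserves energy. Its fibers
are contractions $S_{\beta\alpha}(\lambda):L^2(\sph'_a)\to L^2(\sph'_b)$, defined
at first for almost every $\lambda>\max(E_\alpha,E_\beta)$.

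The classical objects are the following time-parametrized counterparts of the
generalized broken bicharacteristics of \cite{Le,V2,V3}.

\begin{Def*}
A \emph{trajectory of energy $\lambda$} is a locally Lipschitz curve $x(t)$ in
$X$, defined on an interval, with two properties.
\begin{enumerate}
\item For each $a$, the component $x_a(t)$ is affine on every subinterval on
which $x(t)\in Y_a$. The \emph{momentum} $\xi(t)=\frac12\dot x_a(t)$, where
$a=a(x(t))$, is thus defined at every $t$.
\item $\lambda-|\xi(t)|^2\in\Lambda'_{a(x(t))}$ for almost every $t$.
\end{enumerate}
\end{Def*}

So collisions conserve the external momentum and the total energy, and particles
stay together only at an eigenvalue or threshold of their subsystem. If
$\xi\in X'_a$ and $x\in X_a$, the line $x+2t\xi$ is outside $X'_a$ at finitely
many times. Let $t_-(\xi,x)$ be the first and $t_+(\xi,x)$ the last of them, with
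$t_\pm=\mp\infty$ if there are none. Let $\cR_{\beta\alpha}$ be the set of
$(\xi,x;\xi',x')\in(X'_b\times X_b)\times(X'_a\times X_a)$ such that
$|\xi|^2+E_\beta$ and $|\xi'|^2+E_\alpha$ have a common value $\lambda$, and some
trajectory of energy $\lambda$ on $\R$ satisfies
\[
x(t)=x'+2t\xi'\quad(t<t_-(\xi',x')),\qquad x(t)=x+2t\xi\quad(t>t_+(\xi,x)).
\]
Let $x^\perp$ be the component of $x$ orthogonal to $\xi$. Applying the map
$(\xi,x)\mapsto(\xi/|\xi|,-|\xi|x^\perp)$ to both entries of the points of energy
$\lambda$ gives a conic set
$\cR_{\beta\alpha}(\lambda)\subset T^*\sph'_b\times T^*\sph'_a$.
We write $\WF'$ and $\WF'_A$ for the $C^\infty$ and analytic wave front relations
of an operator, that is, for the wave front sets of its kernel with the sign of
the second covector reversed.

\begin{thm*}
Assume \textup{(S)} and let $\alpha,\beta$ be stable channels. Then
$S_{\beta\alpha}(\lambda)$ has a weakly continuous version on
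$\{\lambda>\max(E_\alpha,E_\beta):\ \lambda\notin\Lambda\}$, and at every such
energy
\[
\WF'(S_{\beta\alpha}(\lambda))\subset\cR_{\beta\alpha}(\lambda).
\]
If \textup{(A)} holds, then
\[
\WF'_A(S_{\beta\alpha}(\lambda))\subset\cR_{\beta\alpha}(\lambda).
\]
\end{thm*}

The next statement assumes that there are no positive eigenvalues or thresholds.
This is automatic for smooth symbols and for Coulomb potentials \cite{FH2}. We
call $H$ a three-body Hamiltonian if $X_a\cap X_b=\{0\}$ for distinct $a,b\ne0$.

\begin{cor*}
Assume \textup{(S)} and $\Lambda\subset(-\infty,0]$.
\begin{enumerate}
\item For $\lambda>0$, $S_{00}(\lambda)$ extends to compactly supported
distributions $g$ on $\sph'_0$. It maps $H^s_{\rm comp}$ to $H^s_{\rm loc}$, and
\[
\WF^s(S_{00}(\lambda)g)\subset\cR_{00}(\lambda)\circ\WF^s(g),\qquad
s\in\R\cup\{\infty\}.
\]
Under \textup{(A)} this inclusion also holds for $\WF_A$.
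\item If no proper subsystem has a bound state, then $\cR_{00}(\lambda)$ is
contained, off the zero section, in the antipodal map followed by the broken
geodesic flow at time $\pi$.
\item Assume \textup{(A)}, and either that no proper subsystem has a bound state
or that $H$ is a three-body Hamiltonian. Then the kernels
$S_{\beta\alpha}(\lambda)$ of the Theorem are real analytic outside a closed set
of measure zero.
\end{enumerate}
\end{cor*}

The antipodal map in (ii) is absorbed into the definition of the S-matrix in
\cite{V2}. Part (iii) applies, for example, to helium, and to any number of
charges of one sign. As in \cite{V2,V3}, the Theorem is an inclusion. Equality
fails for $V=0$, whereas reflected singularities do occur in general \cite{V0}.
We do not treat threshold channels, or embedded channels in the presence of
slowly decaying forces, and we do not know whether (iii) holds for arbitrary
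bound states.

Our proof is time dependent. We shrink space and time by a factor $h$ and attach
to each solution a wave front set in a compressed phase space, as in
\cite{Le,V2}. The positive commutator method of \cite{V2,V3} gains one half order
of decay at a time. In its place we use exponentially weighted estimates for an
FBI transform, in the manner of Martinez \cite{Ma1}. The transform acts only in
time and in the external variables of a cluster, so it commutes with the internal
potentials. This gives conservation of external momentum. To show that a cluster
cannot stay together at a non-threshold energy, we combine the Mourre estimate
with a complex distortion \cite{Hu,Ge} along a vector field of Graf's type
\cite{Gr}. The main point is that the absence of incoming singularities near a
collision plane forces the distorted solution to grow at an arbitrarily small
exponential rate. The $C^\infty$ case is obtained with distortions of size
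$h\log(1/h)$ and analytic approximation of the potentials, ideas taken from
\cite{Ma2,MRS}. The induction over collision planes which produces trajectories
is modelled on \cite{Le,V2}.

Section~\ref{sec:traj} studies trajectories. Sections~\ref{sec:dist} and
\ref{sec:weights} contain the distortion and the weighted estimates. The wave
front set is defined in Section~\ref{sec:WF}, and the propagation theorem is
proved in Section~\ref{sec:prop}. Section~\ref{sec:wave} localizes the wave
operators, and Section~\ref{sec:S} proves the Theorem and the Corollary. The
Appendix contains the approximation lemma.

\section{The Hamiltonian and broken trajectories}\label{sec:traj}

Under (S), the operator $(\Delta+1)^{-1}(x^a\cdot\nabla V_a)(\Delta+1)^{-1}$ is
compact on $L^2(X^a)$, so the following standard facts are available. The sets
$\Lambda'_a$ are closed, countable and bounded below. If $E\notin\Lambda'_a$,
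there are an open interval $J\ni E$ and $c>0$ with
\begin{equation}\label{eq:mourre}
1_J(H^a)\,i[H^a,A_0]\,1_J(H^a)\ge c\,1_J(H^a),\qquad
A_0=\tfrac12(x^a\cdot D+D\cdot x^a);
\end{equation}
see \cite{PSS,FH1}. An eigenfunction of $H^a$ whose eigenvalue is not in
$\Lambda_a$ decays exponentially \cite{FH2}. For $a\ne0$ the essential spectrum
of $H^a$ is $[\min\Lambda_a,\infty)$, by the HVZ theorem \cite{RS}.

The compressed phase space is
$\cP=\{\zeta=(t,\lambda,x,\xi):\ \xi\in X_{a(x)}\}$. Basic neighborhoods of
$\zeta_*$ are defined by requiring $(t,\lambda,x,\xi_a)$ to be close to
$(t_*,\lambda_*,x_*,\xi_*)$, where $a=a(x_*)$. Bounded sequences have convergent
subsequences, and $(t,\lambda,x,\xi_a)$ is continuous on $\{x\in Y_a\}$. The
\emph{lift} of a trajectory is the continuous curve $(t,\lambda,x(t),\xi(t))$.
Two trajectories on adjacent intervals whose lifts meet combine to a trajectory.

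Since $\dot x^a=0$ almost everywhere on $\{t:x^a(t)=0\}$, a trajectory satisfies
$\dot x=2\xi$ almost everywhere. Hence $|\xi(t)|^2\le\lambda-\min\Lambda$ for all
$t$.

\begin{lemma}\label{lem:traj}
\textup{(i)} While a trajectory stays in $Y_a$, the function $|x^a|^2$ is
$C^{1,1}$. Its derivative is $4x^a\cdot\xi$, and its second derivative is
$8|\xi^a|^2$ almost everywhere.

\textup{(ii)} A locally uniform limit of trajectories with converging energies is
a trajectory, and the lifts converge pointwise.
\end{lemma}

\begin{proof}
(i) Fix $t_*$ and let $b=a(x(t_*))\le a$. Near $t_*$ we have
$x^a\cdot\xi=x^a\cdot\xi_b+x^b\cdot\xi$. The first term is affine, with slope
$2|\xi^a(t_*)|^2$. The second is $O(|t-t_*|)$ with a uniform constant, and it is
$o(|t-t_*|)$ if $\dot x^b(t_*)=0$, which holds for almost every $t_*$. So
$x^a\cdot\xi$ is Lipschitz, with derivative $2|\xi^a|^2$ almost everywhere.

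(ii) The first defining property and the convergence of the lifts follow because
the $Y_a$ are open. Suppose the limit has
$\lambda-|\xi(t_*)|^2\notin\Lambda'_a$, where $a=a(x(t_*))$. Since $\Lambda'_a$
is closed and contains $\Lambda'_b$ for $b\le a$, the approximating trajectories
eventually satisfy $|\xi^a|^2\ge c>0$ almost everywhere on a fixed neighborhood
of $t_*$. By (i), the limit has $|x^a|^2$ strictly convex there, so $t_*$ is
isolated in $\{t:x(t)\in X_a\}$. There are only countably many such $t_*$.
\end{proof}

We note three consequences. First, $\cR_{\beta\alpha}$ is closed, by (ii), the
Arzel\`a--Ascoli theorem, and the lower semicontinuity of $t_-$ and $-t_+$.
Second, if $\lambda\notin\Lambda$ then $|x|^2$ is strictly convex, so a
trajectory of energy $\lambda$ passes through the origin at most once. Third, let
$\alpha$ be discrete. Then
\begin{equation}\label{eq:stay}
\parbox{0.85\textwidth}{a trajectory of energy $|\xi'|^2+E_\alpha$ which equals
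$x'+2t\xi'$ for $t\ll0$ does so for all $t<t_-(\xi',x')$,}
\end{equation}
and likewise with time reversed. Indeed, $\xi_a=\xi'$ as long as the trajectory
is in $Y_a$. An interval on which $x^a\ne0$ would then give
$E_\alpha-|\xi^a|^2\in\Lambda_a$, which is impossible because
$E_\alpha<\min\Lambda_a$.

The next proposition reduces propagation to a tangential and a normal property.

\begin{prop}\label{prop:curves}
Let $F\subset\cP$ be closed, with $\lambda$ and $\xi$ bounded on $F$. Suppose the
following at every $\zeta_*\in F$, where $a=a(x_*)$.
\begin{itemize}
\item[(T)] If $\phi(t,\lambda,x,\xi_a)$ is real and smooth,
$\partial_{x^a}\phi(\zeta_*)=0$, and $\phi|_F$ has a local maximum at $\zeta_*$,
then $(\partial_t+2\xi_*\cdot\partial_x)\phi(\zeta_*)=0$.
\item[(N)] If $\lambda_*-|\xi_*|^2\notin\Lambda'_a$, then $\zeta_*$ is a limit of
points of $F$ at which $x^a\cdot\xi<0$.
\end{itemize}
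Then each $\zeta_*\in F$ is the endpoint of the lift of a trajectory on
$(-\infty,t_*]$, and this lift lies in $F$.
\end{prop}

\begin{proof}
Call $\zeta_*$ good if this holds on some interval $[t_*-\delta,t_*]$. By Zorn's
lemma and the closedness of $F$, a backward trajectory in $F$ can be continued
for all time or until it reaches a point that is not good. So it suffices to show
that every point is good. We use induction on $\dim X^a$, where $a=a(x_*)$.

Suppose first that $\zeta_*$ is a limit of points of $F$ with $x^a\cdot\xi<0$.
Continue each of them backwards as far as possible. By Lemma~\ref{lem:traj}(i),
$x^a\cdot\xi$ remains negative while $x\in Y_a$. Hence $a(x)<a$ there, and the
points encountered are good. The speeds are bounded, so these trajectories exist
for a uniform time. After small time translations, a subsequence converges to the
required trajectory, by Lemma~\ref{lem:traj}(ii).

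Otherwise $x^a\cdot\xi\ge0$ on $F$ near $\zeta_*$. By (N), the line
$x_*+2(t-t_*)\xi_*$ is a trajectory of energy $\lambda_*$ for $t$ near $t_*$. We
show that its lift lies in $F$ for $t<t_*$. Put
\[
\omega=|x^a|^2+|x_a-x_*-2(t-t_*)\xi_a|^2+|\xi_a-\xi_*|^2+|\lambda-\lambda_*|^2 .
\]
Choose $\delta$ so small that $x\in Y_a$ and $x^a\cdot\xi\ge0$ on the compact set
$F'=F\cap\{|t-t_*|\le\delta,\ \omega\le\delta^2\}$. Fix $s\in(t_*-\delta,t_*)$,
and minimize $\phi=t+K\omega$ on $F'\cap\{t\ge s\}$, with $K>1/\delta$. At a
minimum $t\le t_*$ and $\omega\le\delta/K$. If $t>s$ there, it is a local minimum
on $F$. With $b=a(x)\le a$ we then have $\partial_{x^b}\phi=2Kx^b=0$, while
\[
(\partial_t+2\xi\cdot\partial_x)\phi=1+4Kx^a\cdot\xi>0 .
\]
This contradicts (T) for $-\phi$. So $t=s$, and letting $K\to\infty$ gives a
point of $F$ with $t=s$ and $\omega=0$.
\end{proof}

\section{Complex distortion}\label{sec:dist}

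From now on $h$ runs through a sequence tending to $0$. A subscript $h$ denotes
the rescaling $x\mapsto x/h$, so that $H_h=h^2\Delta+\sum V_a(x^a/h)$. The norms
of the Sobolev spaces $H_h^{\pm1}$, defined using $hD$, are written
$\|\cdot\|_{\pm1}$. A \emph{wave} is a family $u(t)=e^{-itH_h/h}u(0)$, bounded in
$L^2(X)$, such that $u(0)$ lies in the range of $1_{(-\infty,L]}(H_h)$ for some
fixed $L$.

We treat the two hypotheses together. A quantity is \emph{negligible} if it is
$O(h^\infty)$ in case (S), and $O(e^{-c/h})$ for some $c>0$ in case (A). There is
a second small parameter $\ep$. In case (A) it is a constant, chosen sufficiently
small after all other data except $h$. In case (S) it is $Nh\log(1/h)$, with $N$
arbitrary. In both cases $h$ is then taken sufficiently small. We write $o(1)$
for quantities that can be made arbitrarily small by these choices, such as $\ep$
and $h/\ep$. We write $A\lesssim B$ if $A\le h^{-C}B$ with $C$ independent of
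$N$. Thus a quantity independent of $\ep$ is negligible if it is
$\lesssim e^{-c\ep/h}$ for some $c>0$. Conversely, a negligible quantity is at
most $e^{-C\ep/h}$ for any preassigned $C$.

In case (A), after increasing $R$ and decreasing $\mu$, we have
\begin{equation}\label{eq:symb}
|\partial^\gamma V_a(z)|\le C_\gamma|z|^{-\rho-|\gamma|},\qquad z\in\Gamma_\mu .
\end{equation}
In case (S) we put $\mu=h^{1/2}$ and use the following lemma, which is proved in
the Appendix.

\begin{lemma}\label{lem:approx}
Assume \textup{(S)} and increase $R$. There are real potentials $\tilde V_a$,
depending on $h$, which are holomorphic in $\Gamma_\mu$ and satisfy
\eqref{eq:symb} uniformly in $h$, and for which
$\partial^\gamma(\tilde V_a-V_a)=O(h^\infty)\langle x^a\rangle^{-|\gamma|}$ on
$X^a$.
\end{lemma}

Let $g\in C_c^\infty(\R)$ equal $1$ on $\spec H\cap(-\infty,L]$. Then
$e^{-it\tilde H_h/h}g(\tilde H_h)u(0)$ is a wave for $\tilde H_h$, and it differs
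from $u(t)$ by $O(h^\infty\langle t\rangle)$. This error does not affect the wave
front set defined below. In the proofs of
Sections~\ref{sec:dist}--\ref{sec:prop} we therefore replace $V_a$ by
$\tilde V_a$, keeping the original sets $\Lambda'_a$. So \eqref{eq:symb} holds in
both cases, and $\ep/\mu=o(1)$.

We next construct the vector fields. Fix $a$. For $z\in X$ let $X_c$ be the
intersection of those $X_b$, $b\le a$, for which $|z^b|\le2R+1$, and put
$F^a(z)=z^c$. This function is bounded and depends only on $z^a$. Let
$\varrho_0\in C_c^\infty(X)$ be even, of integral $1$, and supported in the unit
ball. Define $G^a(z)=z-(F^a*\varrho_0)(z)$ for $z\in X^a$. Then $G^a(z)-z$ is
bounded with all its derivatives, and for $b\le a$,
\begin{align}
G^a(z)^b&=0&&\text{if }|z^b|\le2R,\label{eq:G1}\\
G^a(z)&=z_b+G^b(z^b)&&\text{if }|z^c|>2R+2\text{ for all }c\le a\text{ with }
c\not\le b.\label{eq:G2}
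\end{align}
Indeed, on the unit ball about $z$ we have $F^a(z')^b=z'^b$ in the first case and
$F^a=F^b$ in the second. Put $G^a_h(z)=hG^a(z/h)$.

For a real vector field $Z$ with bounded derivative and for small real $\theta$,
the map
\[
\cU_\theta w(x)=\det(1+\theta Z'(x))^{1/2}\,w(x+\theta Z(x))
\]
is unitary. Suppose that $|Z'|+h|Z''|\le K$, and that $Z^b=0$ on
$\{|x^b|\le2Rh\}$ for every $b$. Then $|Z^b|\le K|x^b|$, and the singular parts
of the potentials are not moved. By \eqref{eq:symb}, the form
$H_\theta=\cU_\theta H_h\cU_\theta^{-1}$ on $H^1_h$ extends holomorphically to
$K|\theta|<c\mu$, where it differs from $H_h$ by $O(K|\theta|)$. In particular,
for small $c$,
\begin{equation}\label{eq:coer}
\re\langle H_\theta w,w\rangle\ge\tfrac12\|w\|_1^2-C\|w\|^2 ,
\end{equation}
with $c$ and $C$ independent of $Z$ and $h$.

Let $\cU^a_\theta$ be the operator in the variable $x^a$ defined by $Z=G^a_h$. By
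\eqref{eq:G1} and \eqref{eq:symb}, as forms on $H^1_h(X^a)$,
\begin{equation}\label{eq:expand}
H^a_\theta:=\cU^a_\theta H^a_h(\cU^a_\theta)^{-1}
=H^a_h-\theta M^a_h+O(|\theta|^2),\qquad|\theta|<c\mu .
\end{equation}
Here $M^a=i[H^a,A]$ with $A=\frac12(G^a\cdot D+D\cdot G^a)$. It is a bounded
symmetric form on $H^1$.

\begin{lemma}\label{lem:mourre}
If $E\notin\Lambda'_a$, there are $c,C>0$ such that, for small $h$,
\[
\langle M^a_hw,w\rangle\ge c\|w\|_1^2-C\|(H^a_h-E)w\|_{-1}^2,\qquad
w\in H^1_h(X^a).
\]
\end{lemma}

\begin{proof}
By scaling and Lemma~\ref{lem:approx}, it suffices to treat $h=1$ and the
original potentials. The operator $A-A_0$ is of first order with bounded
coefficients, so
$\|1_J(H^a)[H^a-E,A-A_0]1_J(H^a)\|\le C|J|$. Hence \eqref{eq:mourre} holds with
$A$ in place of $A_0$ if $J$ is short. Split $w$ by $1_J(H^a)$, and use
$\|(1-1_J(H^a))w\|_1\le C\|(H^a-E)w\|_{-1}$.
\end{proof}

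Waves can be distorted, at a cost proportional to the displacement. The proof
uses the parameter trick for parabolic equations; cf.\ \cite{An}.

\begin{lemma}\label{lem:apriori}
Let $u$ be a wave, and let $O$ be an open set with compact closure in
$Y_a\cap\{|x^a|<\delta\}$. Then $\theta\mapsto\cU^a_\theta u(t)|_O$ extends
holomorphically, with values in $H^1_h(O)$, to a disc $|\theta|<c_O\mu$, and
\[
\|\cU^a_\theta u(t)\|_{H^1_h(O)}\le Ce^{C\delta|\theta|/h}.
\]
The constant $C$ is independent of $O$, $\delta$ and $t$.
\end{lemma}

\begin{proof}
Take $Z=\chi G^a_h(x^a)$, where $\chi\in C_c^\infty(Y_a\cap\{|x^a|<\delta\})$,
$0\le\chi\le1$, and $\chi=1$ on $O$. For small $h$ this field satisfies the
conditions preceding \eqref{eq:coer} for some $K$, and $|Z|\le2\delta$. On $O$ we
have $\cU_\theta=\cU^a_\theta$. Fix $r<c\mu/K$ and put $s=\delta r$. For real
$|\theta|<r$ the function
$w(\sigma)=\cU_{\sigma\theta}e^{(1-\sigma)sH_h/h}u(t)$, $0\le\sigma\le1$, solves
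\begin{equation}\label{eq:parab}
\partial_\sigma w=-\frac shH_{\sigma\theta}w
+\theta\Big(Z_{\sigma\theta}\cdot\nabla
+\frac12\operatorname{div}Z_{\sigma\theta}\Big)w,\qquad
Z_\theta=(1+\theta Z')^{-1}Z .
\end{equation}
Its initial value does not depend on $\theta$ and has norm at most $Ce^{Ls/h}$.
For complex $|\theta|<r$, the last term in \eqref{eq:parab} has norm at most
$C(s/h)\|w\|_1+C\|w\|$. By \eqref{eq:coer} and Lions' theorem \cite{LM}, the
initial value problem is uniquely solvable in $L^2H^1\cap H^1H^{-1}$. The
solution is holomorphic in $\theta$ because the coefficients are. The energy
inequality gives $\|w(1)\|\le Ce^{Cs/h}$. Thus $w(1)=\cU_\theta u(t)$ has a
holomorphic extension, and letting $r$ decrease to $|\theta|$ gives the stated
bound in $L^2$. For the bound in $H^1_h$, apply this to the wave $(H_h+C)u$, and
use $\cU_\theta u=(H_\theta+C)^{-1}\cU_\theta(H_h+C)u$.
\end{proof}

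By analytic continuation, $\cU^a_\theta u$ solves on $\R\times O$ the equation
\begin{equation}\label{eq:disteq}
(hD_t+h^2\Delta_{X_a}+H^a_\theta+I_\theta)\,\cU^a_\theta u=0,\qquad
I_\theta=I_a\big((x+\theta G^a_h(x^a))/h\big).
\end{equation}

\section{Weighted estimates}\label{sec:weights}

Fix $a$. Write $y=(t,x_a)\in\R^d$, $\eta=(-\lambda,\xi_a)$ and $z=x^a$. The
partial FBI transform $T=T_a$ is
\[
Tv(y,\eta,z)=(2\pi h)^{-d/2}(\pi h)^{-d/4}
\int e^{i(y-y')\cdot\eta/h-|y-y'|^2/2h}\,v(y',z)\,dy' .
\]
It commutes with $hD_y$ and with operators in $z$. By Plancherel's theorem,
\begin{equation}\label{eq:planch}
\int|Tv(y,\eta,z)|^2\,d\eta=(\pi h)^{-d/2}\int e^{-|y-y'|^2/h}|v(y',z)|^2\,dy' .
\end{equation}
In particular $T$ is an isometry, and it is local in $y$ up to $O(e^{-c/h})$.

Let $B\subset\R^d$ and $B'\subset X^a$ be open balls with
$\overline{B\times B'}\subset\R\times Y_a$, and let $\chi\in C_c^\infty(B)$. In
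this section norms are taken over $z\in B'$. Let $\phi$ and $\kappa$ be real
functions of $(y,\eta,z)$, bounded with all their derivatives, with
$0\le\kappa\le1$. We assume that on $\supp\kappa$ the point $(y,\lambda,z)$ stays
in a compact subset of $\operatorname{int}\{\chi=1\}\times\R\times B'$. Put
$\|U\|_\phi=\|e^{\ep\phi/h}U\|$, and define $\langle\cdot,\cdot\rangle_\phi$
accordingly. Let $T^\gamma v$ be defined like $Tv$, with the extra factor
$(y'-y)^\gamma$ in the integrand.

\begin{lemma}\label{lem:moments}
If $r\ge\ep\sup|\nabla\phi|$ and $r^2\ge h|\gamma|$, then
$\|T^\gamma v\|_\phi\le(5r)^{|\gamma|}\|Tv\|_\phi$.
\end{lemma}

\begin{proof}
Inserting the factor $e^{k\cdot(y'-y)}$, with $k\in\mathbb C^d$, gives a function
of modulus $e^{h|\re k|^2/2}|Tv(y+h\re k,\eta-h\im k,z)|$. Its weighted norm is at
most $e^{h|k|^2/2+r|k|}\|Tv\|_\phi$. Apply Cauchy's formula on the circles
$|k_j|=\gamma_j/r$. There the exponent is at most $3|\gamma|/2$, and
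$\gamma!\prod_j(r/\gamma_j)^{\gamma_j}\le r^{|\gamma|}$.
\end{proof}

\begin{lemma}\label{lem:I}
Let $\theta\in i[0,\ep]$, and let $v$ be supported in $y\in B$. Then
\[
\|\kappa T(I_\theta v)\|_\phi=o(1)\|Tv\|_\phi,\qquad
\im\langle\kappa T(I_\theta v),\kappa Tv\rangle_\phi=o(1)\,\ep\|Tv\|_\phi^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:symb}, on $B\times B'$ each $y$-derivative of $I_\theta$ is
$O(h^\rho)$, and each $y$-derivative of $\im I_\theta$ is $O(\ep h^\rho)$. Expand
$I_\theta(y',z)$ about $y'=y$, with remainder of order $J$. We estimate the terms
by Lemma~\ref{lem:moments}. We estimate the remainder by \eqref{eq:planch} and by
$\|v\|\le e^{C\ep/h}\|Tv\|_\phi$.

In case (A), $I_\theta$ is holomorphic and $O(h^\rho)$ on a fixed complex
neighborhood of $\bar B$. So for some $K$ the coefficients are at most
$Ch^\rho K^{|\gamma|}$, and the remainder is at most $Ch^\rho(K|y'-y|)^J$. Take
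$r=1/(10K)$ and $J=\lfloor r^2/h\rfloor$. The terms sum to
$O(h^\rho)\|Tv\|_\phi$. Since $(Ks)^Je^{-s^2/4h}\le(Kr)^J=10^{-J}$ for $s\ge0$,
so does the remainder when $\ep$ is small. Both claims follow, because
$h^\rho=o(1)\ep$.

In case (S), take $J$ fixed and large in terms of $N$, and $r=(Jh)^{1/2}$. For
$|\gamma|=1$ we have $T^\gamma v=ih\partial_\eta^\gamma Tv$. Hence, in the
weighted norm,
\[
\kappa T(I_\theta v)=\kappa I_\theta Tv
+\kappa\,\partial_yI_\theta\cdot ih\partial_\eta Tv+O(h^{1+\rho})\|Tv\|_\phi .
\]
This gives the first claim. In the second, $\im I_\theta$ contributes
$O(\ep h^\rho)\|Tv\|^2_\phi$. The real part contributes
$\frac h2\int\kappa^2e^{2\ep\phi/h}\,\partial_y\re I_\theta\cdot
\partial_\eta|Tv|^2$, which is of the same size after an integration by parts.
\end{proof}

For a wave $u$ and for $\theta=i\vartheta$ with $0\le\vartheta\le\ep$, put
\begin{equation}\label{eq:defs}
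v_\theta=\chi\,\cU^a_\theta u,\qquad U=e^{\ep\phi/h}Tv_\theta,\qquad
w=\kappa U,\qquad\cN=\|U\|+1 .
\end{equation}

\begin{prop}\label{prop:basic}
Uniformly in $\vartheta$,
\begin{gather}
\|(hD_y-\eta)^\gamma w\|=o(1)\cN\qquad(|\gamma|=1,2),\label{eq:b0}\\
\|hD_xw\|\le C_0\cN,\label{eq:b1}\\
\langle\phi_tw,w\rangle+2\re\langle\phi_x\cdot hD_xw,w\rangle
-\frac\vartheta\ep\langle M^a_hw,w\rangle=o(1)\cN^2 .\label{eq:b2}
\end{gather}
Here $C_0$ depends only on $H$ and on the bound for $|\lambda|$ on
$\supp\kappa$. If $\kappa$ has compact support, then also
\begin{equation}\label{eq:b3}
\|(H^a_h-\lambda+|\xi_a|^2)w\|_{-1}=o(1)\cN ,
\end{equation}
where the norm is that of $L^2$ in $(y,\eta)$ and of $H_h^{-1}$ in $z$.
\end{prop}

\begin{proof}
For $|\gamma|=1,2$, the function $(hD_y-\eta)^\gamma Tv$ is a combination of
$T^\gamma v$ and $hTv$. So Lemma~\ref{lem:moments}, with $r=C(\ep+h^{1/2})$,
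gives \eqref{eq:b0}, and also the same bound for $U$. Let
\[
Q=e^{\ep\phi/h}(hD_t+h^2\Delta_{X_a}+H^a_\theta)e^{-\ep\phi/h}.
\]
The conjugation replaces $hD$ by $hD+i\ep\nabla\phi$. By \eqref{eq:disteq},
\[
Qw=[Q,\kappa]U-\kappa e^{\ep\phi/h}T(I_\theta v_\theta)
+\kappa e^{\ep\phi/h}T[hD_t+h^2\Delta_{X_a},\chi]\,\cU^a_\theta u .
\]
The last term is $O(e^{(C\ep-c)/h})$, by Lemma~\ref{lem:apriori} and
\eqref{eq:planch}. The second is controlled by Lemma~\ref{lem:I}. The potentials
commute with $\kappa$, so the first term, paired with $w$, is
$O(h)\cN(\|w\|+\|hD_xw\|)$.

Take the real part of $\langle Qw,w\rangle$. Then \eqref{eq:coer}, together with
\eqref{eq:b0} for $hD_t$, gives \eqref{eq:b1}. It follows that
$\im\langle Qw,w\rangle=o(1)\ep\cN^2$. By \eqref{eq:expand},
$\im\langle Qw,w\rangle$ equals $\ep$ times the left side of \eqref{eq:b2}, up to
$O(\ep^2)\cN^2$. This proves \eqref{eq:b2}. Finally, if $\kappa$ has compact
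support, then $Qw$ is $o(1)\cN$ in the norm of \eqref{eq:b3}. By \eqref{eq:b0},
\eqref{eq:b1} and \eqref{eq:expand}, so is
$Qw-(H^a_h-\lambda+|\xi_a|^2)w$.
\end{proof}

Each application of this proposition will show that $\|w\|\le\cN/2$. We record
that
\begin{equation}\label{eq:absorb}
\|w\|\le\cN/2\quad\Longrightarrow\quad\|U\|\le2\|(1-\kappa)U\|+1 .
\end{equation}

\section{The wave front set}\label{sec:WF}

For a wave $u$, let $\WF_a(u)$ be the closed set of points $(t,\lambda,x,\xi_a)$
that have no neighborhood on which the $L^2$ norm of $T_au$ is negligible. Define
\[
\WF(u)=\{\zeta\in\cP:\ \zeta\in\WF_{a(x)}(u)\}.
\]

\begin{lemma}\label{lem:ell}
There is $K_0$ such that every $(t,x)\in\R\times Y_a$ has a neighborhood $O$ for
which $T_au$ is negligible in $L^2(O\times\{|\lambda|+|\xi_a|\ge K_0\})$.
\end{lemma}

\begin{proof}
The transform of $u$ in $t$ alone is a constant times
$h^{-1/4}e^{-(\lambda-H_h)^2/2h}u(t)$. This disposes of $|\lambda|\ge L'$, for
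some $L'$. Now use Proposition~\ref{prop:basic} with $\theta=0$. Take $\kappa$
supported in $\{|\lambda|\le L'+1,\ |\xi_a|\ge K\}$, where $K=2C_0+2$. Take
$\phi$ supported in $\{\kappa=1\}$ and equal to $1$ on
$O\times\{|\lambda|\le L',\ |\xi_a|\ge K+1\}$. By \eqref{eq:b0} and
\eqref{eq:b1}, $K\|w\|\le(C_0+1)\cN$. So $\|U\|$ is bounded, by
\eqref{eq:absorb}, and $Tv_0=O(e^{-\ep/h})$ on $\{\phi=1\}$.
\end{proof}

\begin{lemma}\label{lem:compat}
Over $Y_a$, the set $\WF_a(u)$ is the image of $\WF(u)$ under
$\xi\mapsto\xi_a$. The set $\WF(u)$ is closed, and $\lambda$ and $\xi$ are
bounded on it.
\end{lemma}

\begin{proof}
Let $b=a(x)\le a$. Then $T_b=T'T_a$, where $T'$ is the transform in
$X_b\cap X^a$; call its frequency variable $\xi'$. By \eqref{eq:planch} for $T'$,
the function $T_au$ is negligible near $(t,\lambda,x,\xi_a)$ if and only if
$T_bu$ is negligible on the product of a neighborhood of this point with the
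whole $\xi'$-space. By Lemma~\ref{lem:ell} and compactness, this means that no
point of $\WF_b(u)$ lies over it. The remaining claims follow from this and from
Lemma~\ref{lem:ell}.
\end{proof}

\section{Propagation of singularities}\label{sec:prop}

We verify the hypotheses of Proposition~\ref{prop:curves} for $F=\WF(u)$. Fix
$\zeta_*\in\cP$, let $a=a(x_*)$, and center $B\times B'$ at $(t_*,x_*)$, with
$\chi=1$ near the center. We use the notation \eqref{eq:defs}.

\begin{prop}\label{prop:T}
The set $\WF(u)$ has property \textup{(T)}.
\end{prop}

\begin{proof}
Let $\phi$ be as in (T), and suppose that
$\ell=(\partial_t+2\xi_*\cdot\partial_x)\phi(\zeta_*)\ne0$. Subtract from $\phi$
its value at $\zeta_*$ and the squared distance to $\zeta_*$. By
Lemma~\ref{lem:compat}, we then have $\phi<0$ on
$\WF_a(u)\setminus\{\zeta_*\}$ near $\zeta_*$. Choose $\kappa$, equal to $1$ near
$\zeta_*$, with support so small that
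$|\phi_t+2\xi_a\cdot\phi_{x_a}-\ell|+|\phi_z|\le\nu$ there. Modify $\phi$ away
from $\supp\kappa$ so that it is negative on $\WF_a(u)\setminus\{\zeta_*\}$ and
is a negative constant outside a small compact set. Then add a constant
$\delta>0$ so small that $\phi$ remains negative outside that compact set and on
$\WF_a(u)\cap\supp(1-\kappa)$.

With $\theta=0$, estimates \eqref{eq:b0}--\eqref{eq:b2} give
$|\ell|\,\|w\|^2\le(C\nu+o(1))\cN^2$. So $\|w\|\le\cN/2$ if $\nu$ is small. On
the compact set $\{\phi\ge0\}\cap\supp(1-\kappa)$ the function $Tv_0$ is
negligible, so $\|(1-\kappa)U\|$ is bounded. By \eqref{eq:absorb}, $\|U\|$ is
bounded too. Hence $Tv_0=O(e^{-\delta\ep/2h})$ near $\zeta_*$, which contradicts
$\zeta_*\in\WF(u)$.
\end{proof}

For the normal estimate we first show that the distortion does not amplify a wave
that has no incoming singularities. We use the two constants theorem, that is,
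the subharmonicity of $\log\|f(\theta)\|$ for a holomorphic function $f$ with
values in a Hilbert space.

\begin{lemma}\label{lem:outgoing}
Let $\Omega$ be a compact set of points $(y,\eta,z)$ with
$y\in\operatorname{int}\{\chi=1\}$ and $z\in B'$. Suppose that $x^a\cdot\xi\ge0$
at all points of $\WF(u)$ lying over $\Omega$. Then, for every $\nu>0$,
\[
\|Tv_\theta\|_{L^2(\Omega)}\lesssim e^{\nu\ep/h}\qquad
\text{uniformly for }\theta\in i[0,\ep].
\]
\end{lemma}

\begin{proof}
It suffices to work near one point $(\hat y,\hat\eta,\hat z)\in\Omega$. Let
$b\le a$ be the index of its spatial position. Split
$z=(z',z'')\in(X_b\cap X^a)\oplus X^b$, so that $\hat z=(\hat z',0)$. By
\eqref{eq:G2}, near $\hat z$ and for small $h$ we have
$\cU^a_\theta=\mathcal D_\theta\,\cU^b_\theta$, where $\mathcal D_\theta$ is the
unitary dilation of $z'$ by $1+\theta$. If $b=a$, the claim is immediate from
Lemma~\ref{lem:apriori}, so assume $b<a$. Let $T'$ be the transform in $z'$, and
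put
\[
\Xi=\{\xi':\ |\xi'|\le K_0,\ \hat z'\cdot\xi'\ge-\nu/4\}.
\]
By the hypothesis and Lemma~\ref{lem:ell}, $T_bu$ is negligible on the product of
a neighborhood of $(\hat y,\hat\eta,\hat z)$ with the complement of $\Xi$. Take a
small ball $B''$ about $\hat z'$ and a cutoff $\chi'(z')$ of small support, equal
to $1$ near $\overline{B''}$. Write
\[
Tv_0=f_1+f_2,\qquad f_1=\mathcal Q\,Tv_0,\qquad
\mathcal Q=T'^*1_{B''\times\Xi}\,T'\chi' .
\]
Then $f_2$ is negligible near $(\hat y,\hat\eta,\hat z)$.

The kernel of $T'^*$ is entire in $z'$. At $(1+\theta)z'$, its exponential factor
has modulus at most
\[
\exp\big((-\im\theta\;z'\cdot\xi'+\tfrac12(\im\theta)^2|z'|^2)/h\big).
\]
This is at most $e^{\nu\ep/2h}$ if $\theta\in i[0,\ep]$, $\xi'\in\Xi$, and $z'$
is close to $\hat z'$. Moreover
\[
\cU^a_\theta f_1=\mathcal D_\theta\,\mathcal Q\,T\chi\,\cU^b_\theta u .
\]
On the region involved, which lies in $Y_b$, Lemma~\ref{lem:apriori} for the
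index $b$ bounds $\cU^b_\theta u$ by $Ce^{C\delta|\theta|/h}$ when
$|z''|<\delta/2$. Choose $C\delta\le\nu/2$. Then
$\|\cU^a_\theta f_1\|\lesssim e^{\nu\ep/h}$ near our point, for
$\theta\in i[0,\ep]$.

The same formulae and Lemma~\ref{lem:apriori} show that, on a small neighborhood
of the point, $\cU^a_\theta f_2=Tv_\theta-\cU^a_\theta f_1$ is holomorphic for
$|\theta|<c\mu$, with norm $\lesssim e^{C|\theta|/h}$. For real $\theta$ it is
uniformly negligible, if $c$ is small. Apply the two constants theorem in an
upper half disc. In case (A) take a fixed radius. The harmonic measure of the
arc, seen from $\theta\in i[0,\ep]$, is then $O(\ep)$. In case (S) take the
radius $2\ep$. The bound on the arc is then a power of $h$, and the harmonic
measure of the diameter is bounded below. In both cases $\cU^a_\theta f_2$ is
negligible for $\theta\in i[0,\ep]$.
\end{proof}

\begin{prop}\label{prop:N}
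The set $\WF(u)$ has property \textup{(N)}.
\end{prop}

\begin{proof}
Suppose that $E=\lambda_*-|\xi_*|^2\notin\Lambda'_a$ and that
$x^a\cdot\xi\ge0$ on $\WF(u)$ near $\zeta_*$. We must show that
$\zeta_*\notin\WF(u)$. Lemma~\ref{lem:outgoing} applies to some compact
neighborhood $\Omega$ of $\zeta_*$. By Lemma~\ref{lem:apriori},
$\|v_\theta\|\le Ce^{C_1\ep/h}$ for $|\theta|\le\ep$.

Let $\nu>0$ be small. Choose $\kappa$, equal to $1$ near $\zeta_*$ and supported
in the interior of $\Omega$, with $|\lambda-|\xi_a|^2-E|\le\nu$ on its support.
Choose $\phi$ such that
\begin{align*}
&\phi=\delta_1>0\ \text{ near }\zeta_*,&&|\nabla\phi|\le\nu\ \text{ on }
\supp\kappa,\\
&\phi\le0\ \text{ on }\supp(1-\kappa),&&\phi=-C_1\ \text{ off }\Omega .
\end{align*}
This is possible if $\delta_1$ is small. For $\vartheta\in[\ep/2,\ep]$,
estimates \eqref{eq:b1}--\eqref{eq:b3} give
\[
\langle M^a_hw,w\rangle\le(C\nu+o(1))\cN^2,\qquad
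\|(H^a_h-E)w\|_{-1}\le(\nu+o(1))\cN ,
\]
with $C$ independent of $\nu$. By Lemma~\ref{lem:mourre}, $\|w\|\le\cN/2$ if
$\nu$ is small enough. By Lemma~\ref{lem:outgoing} and the choice of $\phi$, we
have $\|(1-\kappa)U\|\lesssim e^{\delta_1\ep/2h}$. Hence \eqref{eq:absorb} shows
that, on a fixed neighborhood of $\zeta_*$,
\[
\|Tv_\theta\|\lesssim e^{-\delta_1\ep/2h},\qquad\theta\in i[\ep/2,\ep].
\]

It remains to return to $\theta=0$. Shrink the neighborhood so that
$|z|<\delta/2$ on it. By Lemma~\ref{lem:apriori},
$\|Tv_\theta\|\le Ce^{2C\delta\ep/h}$ there for $|\theta|\le2\ep$, with $C$
independent of $\delta$. In the disc $|\theta|<2\ep$ slit along $i[\ep/2,\ep]$,
the harmonic measure of the slit seen from $0$ is a universal constant $c_0>0$.
Therefore
\[
\|Tv_0\|\lesssim\exp\big((2C\delta-c_0\delta_1/2)\,\ep/h\big)
\]
on this neighborhood. For small $\delta$, this shows that $Tv_0$ is negligible
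there.
\end{proof}

\begin{thm}\label{thm:prop}
Assume \textup{(S)} or \textup{(A)}, with the corresponding meaning of
negligible. The wave front set of a wave is a union of lifts of trajectories
defined on all of $\R$.
\end{thm}

\begin{proof}
Backward trajectories exist by Lemma~\ref{lem:compat} and
Propositions~\ref{prop:curves}, \ref{prop:T} and \ref{prop:N}. Forward ones come
from the wave $\overline{u(-t)}$, whose wave front set is the image of $\WF(u)$
under $(t,\lambda,x,\xi)\mapsto(-t,\lambda,x,-\xi)$.
\end{proof}

\section{The wave operators}\label{sec:wave}

We return to the original potentials. Let $\alpha$ be a stable channel and let
$m=\dim X_a$. We use modifiers in position space, following Yafaev \cite{Ya}. A
\emph{modifier} is a real function $\Theta(t,p)$, defined for $p\in X'_a$ and
large $t$, such that, locally uniformly in $p$,
\[
\partial_t^j\partial_p^\gamma\Theta=O(t^{1-\rho-j}),\qquad
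\partial_t^j\partial_p^\gamma r=O(t^{-1-\rho-j}),\qquad
r:=\partial_t\Theta+\frac{(\nabla_p\Theta)^2}{4t^2}+I_a(2tp).
\]
In case (A) we require these bounds for a holomorphic extension to large $t$ in a
sector about $\R_+$ and to $p$ near a given point. Modifiers exist. Put
$\Theta_0=0$, $t_0(p)=R\sum_{b\not\le a}|p^b|^{-1}$, and
\[
\Theta_{k+1}=-\int_{t_0(p)}^t\Big(I_a(2sp)+\frac{(\nabla_p\Theta_k)^2}{4s^2}\Big)ds .
\]
By induction, $\Theta_{k+1}-\Theta_k$ is a symbol in $t$ of order
$\max(1-(k+1)\rho,0)$. It follows that $\Theta_k$ is a modifier once $k\rho>1$.
One may take $\Theta=0$ for short-range potentials, after decreasing $\rho$, and
Dollard's $\Theta=-I_a(2p)\log t$ for Coulomb potentials. For a discrete channel
any modifier may be used below. For the other stable channels we take
$\Theta=0$.

In this section $p=x_a/2t$ and $z=x^a/h$. For $F=F(t,p,z)$ and $t>0$, put
\[
\cJ F=(2it)^{-m/2}h^{-(n-m)/2}
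\exp\Big(\frac ih\Big(\frac{|x_a|^2}{4t}-tE_\alpha\Big)+i\Theta(t/h,p)\Big)F .
\]
This is isometric at each time. A direct calculation gives
$(hD_t+H_h)\cJ=\cJ\cL$, where
\begin{gather*}
\cL=hD_t+\frac{(hD_p)^2}{4t^2}+\tfrac12(v\cdot hD_p+hD_p\cdot v)
+(H^a-E_\alpha)+q,\\
v=\frac h{2t^2}\nabla_p\Theta(t/h,p),\qquad
q=r(t/h,p)+I_a(2tp/h+z)-I_a(2tp/h).
\end{gather*}
Let $p$ stay in a small ball with closure in $X'_a$. With all derivatives in
$(t,p)$,
\begin{equation}\label{eq:vq}
v=O(h^\rho t^{-1-\rho}),\qquad
q=O(h^{1+\rho}t^{-1-\rho}\langle z\rangle)\quad\text{for }|z|\le ct/h .
\end{equation}
Let $\cH^k_\sigma=e^{-\sigma\langle z\rangle}H^k(X^a)$, and fix $\sigma>0$ with
$\psi_\alpha\in\cH^2_{2\sigma}$. Put $q_0=q\,1_{|z|\le1/h}$, and let $\cL_0$ be
$\cL$ with $q_0$ in place of $q$. For large $t$,
\begin{equation}\label{eq:tail}
\|(\cL-\cL_0)F\|\le Ct^{-1-\rho}e^{-c/h}
\sum_{|\gamma|\le2}\|(hD_p)^\gamma F\|_{L^2(X_a;\cH^2_\sigma)} .
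\end{equation}
For $|z|\le ct/h$ this follows from \eqref{eq:vq}. For $|z|\ge ct/h$ it follows
from the $\Delta$-boundedness of $I_a$.

With $h=1$, these bounds and Cook's argument show that
\[
W^+_\alpha f=\lim_{t\to\infty}e^{itH}\cJ(f\otimes\psi_\alpha)(t),\qquad
f\in C_c^\infty(X'_a),
\]
exists and extends to an isometry. The time derivative of the phase at fixed $x$
is $-|p|^2-E_\alpha+O(t^{-\rho})$, so $W^+_\alpha$ intertwines multiplication by
$|p|^2+E_\alpha$ with $H$. For $\Theta=0$ it is the usual wave operator. We
define $W^-_\alpha f$ by time reversal: it is the complex conjugate of
$W^+_{\bar\alpha}\overline{f(-\,\cdot\,)}$, where $\bar\alpha$ has the
eigenfunction $\bar\psi_\alpha$.

We apply these operators to the coherent states
\[
f_{\xi,x}(p)=(\pi h)^{-m/4}e^{-ix\cdot p/h-|p-\xi|^2/2h}.
\]
Let $(\xi_h,x_h)\to(\xi_*,x_*)\in X'_a\times X_a$, and put $f=f_{\xi_h,x_h}$ and
$\lambda_*=|\xi_*|^2+E_\alpha$. Let $\chi$ be a cutoff to a small ball about
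$\xi_*$, equal to $1$ near $\xi_*$. Let $u$ be the wave whose initial value is
the unitary rescaling of $W^+_\alpha\chi f$.

\begin{prop}\label{prop:wave}
There is $\tau$ such that the following hold for every $s>\tau$.
\begin{enumerate}
\item For each neighborhood $O$ of $x_*+2s\xi_*$, the norm of $u(t)$ in
$L^2(X\setminus O)$ is negligible, uniformly for $t$ near $s$.
\item The only possible point of $\WF(u)$ at time $s$ is
$(s,\lambda_*,x_*+2s\xi_*,\xi_*)$.
\end{enumerate}
If $\alpha$ is not discrete, one may take $\tau=t_+(\xi_*,x_*)$.
\end{prop}

\begin{proof}
If $F(t)\to f\otimes\psi_\alpha$ as $t\to\infty$, then Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
\|u(t)-\cJ\chi F(t)\|\le h^{-1}\int_t^\infty\|\cL\chi F(t')\|\,dt' .
\end{equation}
We construct $F$ for $t\ge\tau$ so that the right side is negligible. We take
$\tau$ so large that the point $\xi_*+x_*/2t$ stays in a compact subset of
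$\operatorname{int}\{\chi=1\}$. Note that $[\cL,\chi]$ is of first order in
$hD_p$, with coefficients $O(t^{-1-\rho})$.

Let $\alpha$ be discrete. Let $\Pi$ be the eigenprojection of $H^a$ at
$E_\alpha$, and put $R'=(H^a-E_\alpha)^{-1}(1-\Pi)$. After decreasing $\sigma$,
both are bounded from $\cH^0_{\sigma'}$ to $\cH^2_{\sigma'}$ for
$0\le\sigma'\le2\sigma$, by \cite{CT}. In each of the two cases below we
conjugate $\cL_0$ to the form $P+(H^a-E_\alpha)+B$, where $P$ does not act in
$z$. Let $P^{-1}$ denote the inverse with zero data at $t=\infty$, and put
\[
\cK=-P^{-1}\Pi B-R'(P+B).
\]
If $PA_0=0$ and $\Pi A_0=A_0$, then
\begin{equation}\label{eq:iter}
(P+H^a-E_\alpha+B)\sum_{j<J}\cK^jA_0=(P(1-\Pi)+B)\,\cK^{J-1}A_0 .
\end{equation}

\emph{Case \textup{(S)}.} We use a wave packet expansion, as in \cite{Ha}. Cut
off $v$ and $q_0$ in $p$, outside $\supp\chi$. Let $(p(t),k(t))$ be the
Hamiltonian orbit of $\ell=|k|^2/4t^2+v\cdot k$ that tends to $(\xi_h,-x_h)$ as
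$t\to\infty$. By \eqref{eq:vq}, it is within $O(h^\rho)$ of
$(\xi_h+x_h/2t,-x_h)$. Define $S$ by $\dot S=k\cdot\dot p-\ell$ and
$S(\infty)=-x_h\cdot\xi_h$, and set
\[
F=h^{-m/4}e^{i(S(t)+k(t)\cdot(p-p(t)))/h}A(t,Y,z),\qquad Y=h^{-1/2}(p-p(t)).
\]
The terms of orders $0$ and $1$ in the Taylor expansion of $\ell$ cancel. This
leaves
\[
P=h(D_t+D_Y^2/4t^2),\qquad B=h^{1+\rho}t^{-1-\rho}B_1,
\]
where $B_1$ is a first order operator in $Y$. Its coefficients and their
$(t,Y)$-derivatives are $O(\langle Y\rangle^2\langle z\rangle)$, uniformly in
$h$. Consider the Fr\'echet space of those $A$ for which all $t$-derivatives of
$\Pi A$ and of $t^{1+\rho}(1-\Pi)A$ are bounded, for $t\ge\tau$, in the Schwartz
space in $Y$ with values in $\cH^2_{\sigma'}$, for every $\sigma'<2\sigma$. Since
\[
P^{-1}A=-\frac ih\int_t^\infty e^{i(1/t-1/t')D_Y^2/4}A(t')\,dt' ,
\]
the operators $h^{-\rho}\cK$ are equicontinuous on this space. Take
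$A_0=e^{iD_Y^2/4t}\pi^{-m/4}e^{-|Y|^2/2}\psi_\alpha$ and
$A=\sum_{j<J}\cK^jA_0$. By \eqref{eq:iter} and \eqref{eq:tail}, the right side of
\eqref{eq:duhamel} is $O(h^{(J-1)\rho})$, and $J$ is arbitrary.

The function $\cJ\chi F$ has property (i). It is an oscillatory function whose
phase is real and locally bounded in $C^\infty$ in $(t,x_a)$. On the line, the
differential of the phase tends to $(-\lambda_*,\xi_*)$. Each derivative of the
amplitude costs $h^{-1/2}$. Integration by parts in $T_a\cJ\chi F$ now gives
(ii).

\emph{Case \textup{(A)}.} Here we truncate the expansion after about $1/h$ steps,
as in exponential adiabatic theory \cite{Ne}. The function
$g=e^{ihD_p^2/4t}f$ is a Gaussian $h^{-m/4}g_0(t)e^{i\varphi(t,p)/h}$. Here
$\varphi$ is quadratic in $p$, and $g_0$ and the coefficients of $\varphi$ are
holomorphic and bounded for $1/t$ near $0$. For real arguments,
$\im\varphi\ge c|p-\xi_h-x_h/2t|^2$. Put $F=gA$. Then $P=hD_t$ and
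\[
B=\frac{(hD_p)^2+2\nabla_p\varphi\cdot hD_p}{4t^2}
+v\cdot(hD_p+\nabla_p\varphi)+\frac h{2i}\operatorname{div}v+q_0
=t^{-1-\rho}\sum_{|\gamma|\le2}B_\gamma(hD_p)^\gamma .
\]
The $B_\gamma$ are holomorphic in $(t,p)$ and bounded on $\cH^0_\sigma$, and the
coefficient with $\gamma=0$ is $O(h^\rho)$. Let $r_0$ be small, with
$\supp\chi\subset\{|p-\xi_*|<r_0\}$. Let $0<\delta<1$ and
$J=\lfloor\delta/h\rfloor$. For $0\le j\le J$ consider the complex domains
\[
\Omega_j=\{\dist(t,[\tau,\infty))<3-j/J,\quad|p-\xi_*|<(3-j/J)r_0\}.
\]
With $\omega(t)=\frac J4(\tau/\re t)^\rho$, define for holomorphic $A$
\[
\|A\|_j=\sup_{\Omega_j}\,e^{-\omega}\big(\|\Pi A\|_{\cH^2_\sigma}
+|t/\tau|^{1+\rho}\|(1-\Pi)A\|_{\cH^2_\sigma}\big).
\]
For large $\tau$ we have $\omega\le J/2$ and $|\omega'|\le J$. By Cauchy's
inequalities, each derivative $hD$ costs a factor $ChJ\le C\delta$ in passing
from $\Omega_j$ to $\Omega_{j+1}$. So on $\Omega_{j+1}$, for small $h$,
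\[
\|BA\|_{\cH^0_\sigma}\le C\delta|t|^{-1-\rho}e^\omega\|A\|_j,\qquad
\|hD_t(1-\Pi)A\|_{\cH^0_\sigma}\le C\delta|t/\tau|^{-1-\rho}e^\omega\|A\|_j .
\]
Integration along horizontal rays gives
\[
\frac\delta h\int_t^\infty|t'|^{-1-\rho}e^{\omega(t')}\,dt'
\le C\tau^{-\rho}e^{\omega(t)} .
\]
Therefore $\|\cK A\|_{j+1}\le C(\tau^{-\rho}+\delta)\|A\|_j$, with $C$
independent of $\tau$ and $\delta$. Fix $\tau$ large. Then this factor is at most
$e^{-1}$ for every sufficiently small $\delta$.

Take $A=\sum_{j<J}\cK^j\psi_\alpha$. On $\Omega_J$ we have
$A=O(e^{\delta/2h})$, and the right side of \eqref{eq:iter} is
$O(|t|^{-1-\rho}e^{-\delta/2h})$. The errors from \eqref{eq:tail} and from
$[\cL,\chi]$ are $O(t^{-1-\rho}e^{(\delta-c)/h})$, with $c$ independent of
$\delta$. So the right side of \eqref{eq:duhamel} is negligible for every small
$\delta$, while $\tau$ stays fixed.

Outside a given neighborhood of the line, $\cJ\chi F=O(e^{(\delta-c)/h})$, again
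with $c$ independent of $\delta$. Taking $\delta<c$ proves (i). Near the line,
$\cJ\chi F=e^{i\Psi/h}\tilde A$ with $\Psi=|x_a|^2/4t-tE_\alpha+\varphi$. Both
$\Psi$ and $\tilde A$ are holomorphic in a fixed complex neighborhood in
$(t,x_a)$. We have $\tilde A=O(e^{\delta/h})$ in $L^2(X^a)$, since
$\Theta(t/h,p)=O(h^{\rho-1})$. Also $\im\Psi\ge0$ at real points, and
$d\Psi\to(-\lambda_*,\xi_*)$ on the line. For $\eta\ne(-\lambda_*,\xi_*)$, the
phase in the integral $T_a\cJ\chi F$ is thus non-stationary at $y'=y$, and its
imaginary part is at least $|y-y'|^2/2$. A small deformation of the contour near
$y'=y$ gives the bound $O(e^{(\delta-c)/h})$, with $c$ independent of $\delta$.
Taking $\delta<c$ proves (ii).

\emph{Channels that are not discrete.} Take $F=g\psi_\alpha$. Then
$\cL F=I_a(2tp/h+z)F$. By the decay of $I_a$ and $\psi_\alpha$, and the argument
for \eqref{eq:tail}, the right side of \eqref{eq:duhamel} is negligible for large
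$t$. Here $\cJ F$ is a free Gaussian packet times
$e^{-itE_\alpha/h}\psi_\alpha(x^a/h)$, suitably normalized. It is defined for all
$t$ and has properties (i) and (ii). On a compact time interval on which the line
stays in $X'_a$, it solves the Schr\"odinger equation up to a negligible error.
So it approximates $u$ for all $t>t_+(\xi_*,x_*)$.
\end{proof}

By time reversal, the corresponding statement holds for $W^-_\alpha$ at all times
$s<\tau'$. Here $\tau'=t_-$ if $\alpha$ is not discrete.

\section{The scattering matrix}\label{sec:S}

\begin{prop}\label{prop:elements}
Let $\alpha,\beta$ be stable channels. Then
$\langle S_{\beta\alpha}f_{\xi',x'},f_{\xi,x}\rangle$ is negligible, uniformly on
compact subsets of the complement of $\cR_{\beta\alpha}$ in
$(X'_b\times X_b)\times(X'_a\times X_a)$.
\end{prop}

\begin{proof}
If not, there is a sequence $h\to0$, with centers converging to a point
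$(\xi,x;\xi',x')\notin\cR_{\beta\alpha}$, along which the matrix element is not
negligible. Up to $O(e^{-c/h})$ it equals $\langle u(0),\tilde u(0)\rangle$. Here
$u$ and $\tilde u$ are the waves obtained as in Section~\ref{sec:wave} from
$W^-_\alpha$ and $W^+_\beta$. Let $\tau'$ and $\tau$ be the times that
Proposition~\ref{prop:wave} gives for them. Let $s>\tau$, and put
$\lambda=|\xi|^2+E_\beta$ and $\zeta=(s,\lambda,x+2s\xi,\xi)$.

By \eqref{eq:planch} and unitarity, $\langle u(0),\tilde u(0)\rangle$ is, for
each fixed $t$, the integral of $T_bu\,\overline{T_b\tilde u}$ over the remaining
variables. Average this over $t$ near $s$. By Proposition~\ref{prop:wave} and
Lemmas~\ref{lem:ell} and \ref{lem:compat}, $T_b\tilde u$ is negligible outside
any given neighborhood of $\zeta$, if the time interval is short. Hence
$\zeta\in\WF(u)$.

By Theorem~\ref{thm:prop}, $\zeta$ is the endpoint of a backward trajectory whose
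lift lies in $\WF(u)$. By the incoming version of Proposition~\ref{prop:wave},
this lift agrees with that of the line $x'+2t\xi'$ at all of its times
$t<\tau'$. In particular $\lambda=|\xi'|^2+E_\alpha$. Continue the trajectory by
the line $x+2t\xi$ for $t\ge s$.

If $s<\tau'$ is possible, then $a=b$ and the two lines coincide and never leave
$X'_a$. So our point is in $\cR_{\beta\alpha}$. Otherwise let $s$ decrease to
$\tau$, and use Lemma~\ref{lem:traj}(ii). This gives a trajectory which follows
the incoming line for $t<\tau'$ and the outgoing line for $t>\tau$. For a channel
that is not discrete, the corresponding time is $t_-$ or $t_+$. For a discrete
channel it may be replaced by $t_-$ or $t_+$, by \eqref{eq:stay}. Again our point
is in $\cR_{\beta\alpha}$, a contradiction.
\end{proof}

\begin{proof}[Proof of the Theorem]
Write $\WF$ for the $C^\infty$ wave front set in case (S) and for the analytic
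one in case (A). Let $K$ be the kernel of $S_{\beta\alpha}$. Up to a unimodular
factor and a power of $h$, the matrix element in
Proposition~\ref{prop:elements} is the FBI transform of $K$ at the point
$(\xi,\xi')$ and the covector $(-x,x')$. A nonzero covector lies outside the wave
front set of a tempered distribution exactly when this transform is uniformly
negligible near it \cite{Sj,De,Ma1}. Since $\cR_{\beta\alpha}$ is closed, over
$X'_b\times X'_a$ we get
\[
\WF(K)\subset\{(\xi,\xi';-x,x'):\ (\xi,x;\xi',x')\in\cR_{\beta\alpha}\}.
\]

In the coordinates $\xi=(\lambda-E_\beta)^{1/2}\omega$ we have
\[
-x\cdot d\xi=t_c\,d\lambda-|\xi|x^\perp\cdot d\omega,\qquad
t_c=-x\cdot\xi/2|\xi|^2 .
\]
Here $t_c$ is the time at which the line is closest to the origin. Up to a
positive analytic factor,
$K=\delta(\lambda-\lambda')\,k(\lambda,\omega,\omega')$, where $k$ is the kernel
of $S_{\beta\alpha}(\lambda)$ regarded as a distribution in all three variables.
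Thus $k$ is a push-forward in $\lambda'$, proper on the support. We use the rules
for push-forward, restriction and composition in
\cite[Sections 8.2 and 8.5]{Ho}, which hold in both categories. They show that
every covector in $\WF(k)$ has the form
$(t_c,-|\xi|x^\perp,|\xi'|x'^\perp)$ for a point of $\cR_{\beta\alpha}$ with
$t'_c=0$.

Let $\lambda\notin\Lambda$, and suppose that $x^\perp=x'^\perp=0$. Then
$t_-=t'_c$ and $t_+=t_c$, and the trajectory is at the origin at both of these
times. It passes through the origin at most once, so $t_c=t'_c=0$. Hence
$\WF(k)$ contains no nonzero multiple of $d\lambda$ over such energies. It
follows that $k$ is a continuous function of $\lambda\notin\Lambda$ with values
in distributions, and that its restriction to each such $\lambda$ has wave front
relation in $\cR_{\beta\alpha}(\lambda)$. The corresponding operators are
contractions on $L^2$ for almost every $\lambda$. By continuity and density they
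are contractions for every $\lambda\notin\Lambda$, and they depend weakly
continuously on $\lambda$.
\end{proof}

\begin{proof}[Proof of the Corollary]
(i) Consider a trajectory that defines a point of $\cR_{00}(\lambda)$ with
$x'^\perp=0$. Then $x(t_*)=0$ for some $t_*$. Since $|\xi(t)|^2\ge\lambda$ almost
everywhere, Lemma~\ref{lem:traj}(i) gives $|x(t)|\ge2\lambda^{1/2}(t-t_*)$ for
$t>t_*$. It also gives $|x|''=(|\dot x|^2-(|x|')^2)/|x|\ge0$ there. The slope of
$|x|$ tends to $2\lambda^{1/2}$, so $|x(t)|=2\lambda^{1/2}(t-t_*)$. This forces
$x^\perp=0$. By symmetry, neither covector in $\WF'(S_{00}(\lambda))$ vanishes.
The extension to distributions and the statements for $\WF^\infty$ and $\WF_A$
now follow from the composition rule.

It also follows that, after localization in coordinate patches, the Fourier
transform of the kernel decreases rapidly outside a cone
$C^{-1}|k'|\le|k|\le C|k'|$. Let $P_j$ be Littlewood--Paley projections. Then
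$P_jS_{00}(\lambda)P_l$ is $O(2^{-N\max(j,l)})$ for every $N$ when $|j-l|$
exceeds a fixed constant. It is uniformly bounded otherwise, since
$S_{00}(\lambda)$ is a contraction. This proves boundedness on $H^s$. Now take a
covector outside $\cR_{00}(\lambda)\circ\WF^s(g)$. The covectors related to it by
$\WF'(S_{00}(\lambda))$ form a closed cone disjoint from $\WF^s(g)$. Write
$g=g_1+g_2$ with $g_1\in H^s_{\rm comp}$ and with $\WF^\infty(g_2)$ disjoint from
this cone. The statement for $\WF^s$ follows.

(ii) Suppose that $|\xi|$ is almost everywhere constant on one side of $t_*$, and
let $a=a(x(t_*))$. Then $x^a$ has constant speed $v$ on that side near $t_*$, and
$|x^a|=v|t-t_*|$ by Lemma~\ref{lem:traj}(i). So the trajectory is straight there.
Without bound states, $|\xi|^2=\lambda$ almost everywhere. Hence the trajectories
that define $\cR_{00}(\lambda)$ have finitely many breaks, and
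$|x(t)|^2=|x^\perp|^2+4\lambda(t-t_c)^2$ for all $t$. If $x^\perp\ne0$, the curve
$x(t)/|x(t)|$ therefore has the same angular speed as for a straight line, so its
length is $\pi$. It consists of arcs of great circles, and it obeys the law of
reflection, because $\xi_a$ is conserved. It starts at $-\xi'/|\xi'|$ in the
direction $x'^\perp$ and ends at $\xi/|\xi|$ in the direction $-x^\perp$. This is
(ii).

(iii) In the three-body case, near a point of $X'_a$ with $a\ne1$, the condition
$\Lambda\subset(-\infty,0]$ gives $|\xi^a|^2=\max(\lambda-|\xi_a|^2,0)$ almost
everywhere. So the speed is constant on each side of the single possible passage
through the origin. By the argument for (ii), in both cases of (iii) the relevant
trajectories have finitely many breaks. It remains to see that their directions
$(\omega,\omega')$, for $(x^\perp,x'^\perp)\ne0$, form a null set. We use a
convexity property familiar for Landau singularities \cite{Ph}.

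Unbroken lines give a subset of a diagonal, which is null. For a trajectory with
breaks at $t_1<\dots<t_J$ and successive momenta $\xi_0,\dots,\xi_J$, record the
indices $a(x(t_j))$ and the numbers $|\xi_j|^2\in\lambda-\Lambda$. There are
countably many such patterns. Let $\tilde\xi_j$ be the momenta of a second
trajectory with the same pattern, and put $d_j=\xi_j-\tilde\xi_j$. Then
$x(t_j)\cdot(d_j-d_{j-1})=0$ and $2\xi_j\cdot d_j=|d_j|^2$. Summation by parts
gives
\[
x(t_J)\cdot d_J-x(t_1)\cdot d_0=\sum_{j=1}^{J-1}(t_{j+1}-t_j)|d_j|^2\ge0 .
\]
The left side is a smooth function of the directions of the second trajectory. It
vanishes at $(\omega,\omega')$, and its differential there is
$(-|\xi|x^\perp,|\xi'|x'^\perp)\ne0$. So no point of the set of directions with a
given pattern is a point of density of that set, and the set is null. By the
Theorem, the analytic singular support of the kernel, which is closed, lies in
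the union of these sets.
\end{proof}

\appendix

\section{The proof of Lemma~\ref{lem:approx}}

Let $\Phi(s)=\exp(-se^{-1/s})$. In the sector $|\arg s|\le\pi/4$, the function
$\Phi-1$ vanishes to infinite order at $0$, and $\Phi$ decays exponentially at
infinity. Define $\varrho$ on $X^a$ by $\hat\varrho(k)=\Phi(|k|^2)$. It is real
and has integral $1$, and all its higher moments vanish. It is also entire, and
it depends only on $z\cdot z$. For $|\theta|\le\pi/8$, the Fourier transform of
$\varrho(e^{i\theta}x)$ is a unimodular multiple of
$\Phi(e^{-2i\theta}|k|^2)$, by continuation from real dilations. These functions
form a bounded set in the Schwartz space. Hence $\varrho$ decreases rapidly in
every region
\begin{equation}\label{eq:region}
|\im z|\le C+|\re z|/10 .
\end{equation}

After increasing $R$, write $V_a=V^{\rm s}+\sum_{j\ge0}V^{(j)}$. Here $V^{\rm s}$
is supported in $|x|\le R$, the function $V^{(j)}$ is supported where
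$\langle x\rangle$ is comparable to $2^j$, and
$\partial^\gamma V^{(j)}=O(2^{-j(\rho+|\gamma|)})$. Let $\varrho_j$ be the
$L^1$-normalized dilate of $\varrho$ at scale $2^j\mu$, and put
\[
\tilde V_a=V^{\rm s}+\sum_jV^{(j)}*\varrho_j .
\]
If $z\in\Gamma_\mu$ and $x'\in\supp V^{(j)}$, then $(z-x')/2^j\mu$ lies in a
fixed region \eqref{eq:region} for small $h$. So, for every $N$,
\[
|\partial^\gamma(V^{(j)}*\varrho_j)(z)|\le C_{\gamma N}\,2^{-j(\rho+|\gamma|)}
\big\langle\dist(\re z,\supp V^{(j)})/2^j\mu\big\rangle^{-N}.
\]
Summing over $j$ gives holomorphy and \eqref{eq:symb}. At real points, Taylor's
formula and the vanishing of the moments give
\[
|\partial^\gamma(V^{(j)}*\varrho_j-V^{(j)})(x)|\le C_{\gamma N}\,\mu^N
2^{-j(\rho+|\gamma|)}\langle x/2^j\rangle^{-N}.
\]
Summing again, and recalling that $\mu=h^{1/2}$, completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{An} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc.
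Edinburgh Sect. A 115 (1990), 91--107.

\bibitem{Ba} E. Balslev, \emph{Analytic scattering theory for many-body systems
below the smallest three-body threshold}, Comm. Math. Phys. 77 (1980), 173--210.

\bibitem{Bo1} A. Bommier, \emph{Propri\'et\'es de la matrice de diffusion,
2-amas $k$-amas, pour les probl\`emes \`a $N$ corps \`a longue port\'ee}, Ann.
Inst. H. Poincar\'e Phys. Th\'eor. 59 (1993), 237--267.

\bibitem{Bo2} A. Bommier, \emph{Prolongement m\'eromorphe de la matrice de
diffusion pour les probl\`emes \`a $N$ corps \`a longue port\'ee}, M\'em. Soc.
Math. France 59 (1994).

\bibitem{CT} J. M. Combes and L. Thomas, \emph{Asymptotic behaviour of
eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34
(1973), 251--270.

\bibitem{De} J.-M. Delort, \emph{F.B.I. transformation}, Lecture Notes in Math.
1522, Springer, 1992.

\bibitem{FH1} R. Froese and I. Herbst, \emph{A new proof of the Mourre
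estimate}, Duke Math. J. 49 (1982), 1075--1085.

\bibitem{FH2} R. Froese and I. Herbst, \emph{Exponential bounds and absence of
positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87
(1982), 429--447.

\bibitem{Ge} C. G\'erard, \emph{Distortion analyticity for $N$-particle
Hamiltonians}, Helv. Phys. Acta 66 (1993), 216--225.

\bibitem{Gr} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range
quantum systems: a new proof}, Comm. Math. Phys. 132 (1990), 73--101.

\bibitem{Ha} G. Hagedorn, \emph{Semiclassical quantum mechanics I}, Comm. Math.
Phys. 71 (1980), 77--93.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential
operators I}, Springer, 1983.

\bibitem{Hu} W. Hunziker, \emph{Distortion analyticity and molecular resonance
curves}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 45 (1986), 339--358.

\bibitem{IS} D. Iagolnitzer and H. P. Stapp, \emph{Macroscopic causality and
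physical region analyticity in S-matrix theory}, Comm. Math. Phys. 14 (1969),
15--55.

\bibitem{Is} H. Isozaki, \emph{Structures of S-matrices for three body
Schr\"odinger operators}, Comm. Math. Phys. 146 (1992), 241--258.

\bibitem{KS} T. Kawai and H. P. Stapp, \emph{Discontinuity formula and Sato's
conjecture}, Publ. RIMS 12 Suppl. (1977), 155--232.

\bibitem{Le} G. Lebeau, \emph{Propagation des ondes dans les vari\'et\'es \`a
coins}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997), 429--497.

\bibitem{LM} J.-L. Lions and E. Magenes, \emph{Non-homogeneous boundary value
problems and applications I}, Springer, 1972, Chapter 3.

\bibitem{Ma1} A. Martinez, \emph{An introduction to semiclassical and microlocal
analysis}, Springer, 2002.

\bibitem{Ma2} A. Martinez, \emph{Resonance free domains for non globally
analytic potentials}, Ann. Henri Poincar\'e 3 (2002), 739--756.

\bibitem{MRS} A. Martinez, T. Ramond and J. Sj\"ostrand, \emph{Resonances for
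nonanalytic potentials}, Anal. PDE 2 (2009), 29--60.

\bibitem{Ne} G. Nenciu, \emph{Linear adiabatic theory. Exponential estimates},
Comm. Math. Phys. 152 (1993), 479--496.

\bibitem{PSS} P. Perry, I. M. Sigal and B. Simon, \emph{Spectral analysis of
$N$-body Schr\"odinger operators}, Ann. of Math. 114 (1981), 519--567.

\bibitem{Ph} F. Pham, \emph{Singularit\'es des processus de diffusion multiple},
Ann. Inst. H. Poincar\'e Sect. A 6 (1967), 89--204.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics
IV}, Academic Press, 1978.

\bibitem{Sj} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales},
Ast\'erisque 95 (1982).

\bibitem{Sk} E. Skibsted, \emph{Smoothness of $N$-body scattering amplitudes},
Rev. Math. Phys. 4 (1992), 619--658.

\bibitem{V0} A. Vasy, \emph{Structure of the resolvent for three-body
potentials}, Duke Math. J. 90 (1997), 379--434.

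\bibitem{V1} A. Vasy, \emph{Propagation of singularities in three-body
scattering}, Ast\'erisque 262 (2000).

\bibitem{V2} A. Vasy, \emph{Propagation of singularities in many-body
scattering}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001), 313--402;
arXiv:math/9906161.

\bibitem{V3} A. Vasy, \emph{Propagation of singularities in many-body scattering
in the presence of bound states}, J. Funct. Anal. 184 (2001), 177--272;
arXiv:math/9910033.

\bibitem{Ya} D. Yafaev, \emph{Wave operators for the Schr\"odinger equation},
Theoret. and Math. Phys. 45 (1980), 992--998.

\end{thebibliography}

\end{document}
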